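# The ziggurat formula without convexity and without blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barra, Contucci, Mingione and Tantari bounded the pressure of the multi-species Sherrington–Kirkpatrick (SK) model by a "ziggurat" functional, assuming a fixed number of species and a positive semi-definite interaction. We determine the pressure of the Ising spin glass with an arbitrary variance profile and arbitrary external fields, at every temperature, up to an explicit error. The error is small whenever the row sums of the profile are bounded and its entries are small. The profile may be indefinite and sparse, and every spin may be its own species. In particular, on every $d$-regular graph and in any uniform field, the pressure is within $O(d^{-1/12})$ of the Parisi value.

## 1. Introduction

### 1.1 The model

Let $S$ be a symmetric $N\times N$ matrix with nonnegative entries, let $h\in\mathbb R^N$, and let $(g_{ij})_{i,j\le N}$ be independent standard Gaussians. Set
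$$
H(\sigma)=\sum_{i,j}\sqrt{S_{ij}}\,g_{ij}\sigma_i\sigma_j,\qquad
P_N=\frac1N\,\mathbb E\log\sum_{\sigma\in\{\pm1\}^N}e^{H(\sigma)+h\cdot\sigma}.
$$

A *datum* consists of weights $\alpha_1,\dots,\alpha_n>0$ with sum $1$, a symmetric $n\times n$ matrix $D$ with nonnegative entries, and fields $(h_s)_{s\le n}$. The pair $(S,h)$ *realizes* the datum if the sites can be partitioned into sets $I_s$ of sizes $\alpha_sN$ such that
$$
h_i=h_s,\qquad \sum_{j\in I_{s'}}S_{ij}=D_{ss'}\alpha_{s'}\qquad\text{for all }s,s'\text{ and }i\in I_s. \tag{1.1}
$$
There are three basic examples.

* **(a)** The block profile $S_{ij}=D_{ss'}/N$ on $I_s\times I_{s'}$. This is the model of [BCMT], with $D_{ss'}=\Delta^2_{ss'}$.
* **(b)** Any pair $(S,h)$, with $n=N$, $\alpha_s=1/N$ and $D=NS$.
* **(c)** Any profile with constant row sums, in a uniform field, with $n=1$.

For $v\in\mathbb R^n$ put
$$
\xi(v)=\sum_{s,s'}\alpha_s\alpha_{s'}D_{ss'}v_sv_{s'},\qquad (Lv)_s=2\sum_{s'}D_{ss'}\alpha_{s'}v_{s'} .
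$$

A *path* is a bounded, nondecreasing, right-continuous map $q:[0,1)\to[0,\infty)$. We identify it with its law $\mu$ under Lebesgue measure. Take $Q\ge\sup q$, let $\zeta(r)=\mu([0,r])$, and solve the Parisi equation
$$
\Phi_r+\tfrac12\big(\Phi_{yy}+\zeta\,\Phi_y^2\big)=0,\qquad \Phi(Q,y)=\log 2\cosh y-Q/2 .
$$
For a scalar $h$ define $\psi(q;h)=\psi(\mu;h)=\Phi(0,h)$. This does not depend on $Q$.

An *order parameter* is an $n$-tuple $p=(p_s)$ of paths with values in $[0,1]$. The ziggurat functional of [BCMT] can be written as
$$
\mathcal R(p)=\tfrac12\xi(\mathbf 1)+\tfrac12\int_0^1\xi(p)\,du+\sum_s\alpha_s\,\psi\big((Lp)_s;h_s\big).
$$

### 1.2 Previous results

**A fixed number of blocks.** For model (a) with $D$ positive semi-definite, the main theorem of [BCMT] is $P_N\le\inf\mathcal R$. Panchenko [Pa2] proved that $P_N\to\inf\mathcal R$. The case $n=1$ is the Parisi formula [Gu, Ta].

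For indefinite $D$, Mourrat [Mo1] proved a one-sided bound for the bipartite model. Chen, Issa and Mourrat [CIM2] identified the limit at zero field. Boursier and Mourrat [BM] identified it with external fields, as a variational problem over martingales. For vector spins see [CHI] and Ho [Ho2]. Ho obtains the rate $N^{-1/4}$, with a constant depending on the spin dimension and the interaction.

At zero field, balanced block models have the pressure of a one-species model [BS, CIM2, Ho1]. The proofs use concavity of $q\mapsto\psi(q;0)$, which fails in a strong field [Mo1].

In all these works the number of species is fixed and the sites within a species are exchangeable.

**General profiles.** Hachem [Ha] computed the pressure for general, possibly sparse, profiles at high temperature. Montanari and Ren [MR] treat models under a spectral condition, including spin glasses on locally tree-like graphs. At low temperature, the Parisi value was known to arise for Kac models with positive semi-definite kernels [FT] and for random graphs of large degree [DMS].

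### 1.3 New results

We modify the ziggurat functional as follows:
$$
\mathcal G(p)=\tfrac12\xi(\mathbf 1)+\tfrac12\int_0^1\xi(p)\,du+\sum_s\alpha_s\sup_{q}\Big\{\psi(q;h_s)+\tfrac12\int_0^1p_s\,(Lp)_s\log\frac{q}{(Lp)_s}\,du\Big\}.
$$
The supremum is over paths. Throughout the paper, a logarithm multiplied by a zero coefficient counts as zero. Taking $q=(Lp)_s$ shows that $\mathcal G\ge\mathcal R$.

**Theorem 1.** There is a universal constant $C$ with the following property. Let $(S,h)$ realize a datum, let $B\ge1$ be an upper bound for the row sums of $S$, and put
$$
\varepsilon=\frac1{NB^2}\sum_{i,j}S_{ij}^2\ \le\ \frac{\max_{i,j}S_{ij}}{B}.
$$
Then
$$
\Big|P_N-\inf_p\mathcal G(p)\Big|\le CB\,\varepsilon^{1/12}. \tag{1.2}
$$
The infimum is attained at an order parameter $p^*$ with $\mathcal G(p^*)=\mathcal R(p^*)$. If $D$ is positive semi-definite, then $\min\mathcal G=\min\mathcal R$.

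By example (b), the theorem applies to every pair $(S,h)$. The error does not depend on the number of species, their sizes, or the fields. The last assertion does not require $S$ to be positive semi-definite.

Let $P_{\rm SK}(\beta,h)$ be the Parisi value, that is, $\min\mathcal R$ for $n=1$ and $D=\beta^2/2$. Let $P_*=\lim_{\beta\to\infty}P_{\rm SK}(\beta,0)/\beta$ be the SK ground-state constant.

**Corollary 2.** Consider any $d$-regular graph on $N$ vertices, with edge set $E$. Let $(J_{ij})_{ij\in E}$ be i.i.d. with mean $0$, variance $1$ and $\mathbb E|J|^3<\infty$. For all $\beta\ge0$ and $h\in\mathbb R$,
$$
\Big|\frac1N\mathbb E\log\sum_\sigma e^{\frac\beta{\sqrt d}\sum_{ij\in E}J_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i}-P_{\rm SK}(\beta,h)\Big|\le \frac{C(1+\beta^2)}{d^{1/12}}+\frac{C\beta^3\,\mathbb E|J|^3}{d^{1/2}} .
$$
Moreover,
$$
\Big|\frac1{N\sqrt d}\,\mathbb E\max_\sigma\sum_{ij\in E}J_{ij}\sigma_i\sigma_j-P_*\Big|\le \frac{C\,\mathbb E|J|^3}{d^{1/24}} .
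$$

To my knowledge, Theorem 1 is the first formula for general profiles that holds at all temperatures. The following consequences also appear to be new.

1. The pressure of the Edwards–Anderson model on $\mathbb Z^k$ converges to the Parisi value as $k\to\infty$, at every temperature and in every uniform field. This follows from Corollary 2 on tori. The same holds on hypercubes.
2. The Kac limit theorem of [FT] holds without positive semi-definiteness of the kernel, by example (c).
3. Balanced block models, meaning that $\sum_{s'}D_{ss'}\alpha_{s'}$ does not depend on $s$, have the SK pressure in every uniform field. This again follows from (c).
4. For indefinite block models with fields, the limit is a minimum over the ziggurat order parameters of [BCMT].

We treat only two-body interactions, and we do not claim that the exponent $1/12$ is optimal. For a fixed number of blocks, our rate is weaker than that of [Ho2].

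### 1.4 Method and credit

The proof has three new ingredients.

* The functional $\psi(q;h)$ is concave in $\log q$ for every $h$ (Proposition 5).
* The interpolation error is controlled site by site, without any symmetry of the model (Lemma 7).
* For the lower bound we minimize over all $2^N$ a priori weights on configurations. This forces the sampled configuration to have a product law. It replaces the gauge symmetry used in [AL] and the permutation symmetry used in [BM].

Several ideas are borrowed. The interpolation is Guerra's [Gu]. Using log-concavity of the disorder given the sampled configuration is due to Aronow and Lopatto [AL]. Constraining the magnetization in this context is from [BM]. Obtaining concentration at a contact point is from [Mo1]. The diagonal-dominance argument follows [CIM2] and uses a monotonicity property from [Pa1]. The use of the affine minorant in Lemma 3 follows [Mo2, CIM1].

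Below, $C$ denotes universal constants and $\circ$ the entrywise product. Quotients, roots and logarithms of vectors, and inequalities between vectors, are entrywise. Integrals with no variable shown are over $u\in[0,1)$.

## 2. The one-spin functional

Fix a probability measure $\mu$ on $[0,Q]$ and $h\in\mathbb R$, and write $M=\Phi_y$. We use the following standard facts [AC1, AC2, JT].

* For finitely supported $\mu$, $\Phi$ is given by the Cole–Hopf recursion. If $\mu_k\to\mu$ weakly, the corresponding $\Phi$ and $M$ converge uniformly.
* $M$ and $M_y$ are continuous, $M$ is odd in $y$, $|M|<1$, and $0<M_y\le1$.
* Let $\mathsf W$ be a Brownian motion and $d\mathsf X_r=\zeta(r)M(r,\mathsf X_r)\,dr+d\mathsf W_r$, with $\mathsf X_0=h$. Then $\mathsf m_r=M(r,\mathsf X_r)$ satisfies $d\mathsf m_r=M_y(r,\mathsf X_r)\,d\mathsf W_r$.
* We have
$$
\psi(\mu;h)=\max_v\mathbb E\Big[\log2\cosh\Big(h+\int_0^Q\zeta v\,dr+\mathsf W_Q\Big)-\frac12\int_0^Q\zeta v^2dr\Big]-\frac Q2 . \tag{2.1}
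$$
The maximum is over progressively measurable $v$ with $|v|\le1$, and is attained at $v=\mathsf m$.

To $(\mu,h)$ we associate
$$
m=\mathsf m_0\in(-1,1),\qquad \gamma(r)=\mathbb E\,\mathsf m_r^2\in[0,1],\qquad \chi(r)=\int_0^r\gamma(r')\,dr' .
$$
The function $\gamma$ is $C^1$, with $\gamma'(r)=\mathbb E M_y(r,\mathsf X_r)^2>0$. By Gronwall's lemma, $\gamma$ depends continuously on $\mu$ in the uniform norm.

**Lemma 3.** For every probability measure $\tilde\mu$ on $[0,Q]$ and every $\lambda\in\mathbb R$,
$$
\psi(\tilde\mu;\lambda)\ge\psi(\mu;h)+m(\lambda-h)-\tfrac12\int\chi\,d(\tilde\mu-\mu).
$$

*Proof.* Use the control $\mathsf m$ in (2.1) for $(\tilde\mu,\lambda)$. The argument of $\log 2\cosh$ becomes $\mathsf X_Q+\lambda-h+\int_0^Q(\tilde\zeta-\zeta)\mathsf m_r\,dr$. Bound $\log2\cosh$ below by its tangent at $\mathsf X_Q$, which has slope $\mathsf m_Q$. Since $\mathbb E\,\mathsf m_Q\mathsf m_r=\gamma(r)$, we get
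$$
\psi(\tilde\mu;\lambda)-\psi(\mu;h)\ge m(\lambda-h)+\tfrac12\int_0^Q(\tilde\zeta-\zeta)\gamma\,dr .
$$
Finally, $\int_0^Q\zeta\gamma\,dr=\chi(Q)-\int\chi\,d\mu$. ∎

Lemma 3 shows that $\psi$ is convex in $\mu$. Since $\chi$ is $1$-Lipschitz, it also gives
$$
|\psi(q;h)-\psi(\tilde q;h)|\le\tfrac12\int|q-\tilde q| . \tag{2.2}
$$

We need an elementary maximum principle.

**Lemma 4.** Let $\Omega=\mathbb R$ and $\kappa=0$, or let $\Omega=[0,\infty)$ and $\kappa\in\{0,1\}$. Let $f$ be continuous on $[0,T]\times\Omega$, of at most linear growth, $C^2$ in $y$ and right-differentiable in $r$. Suppose that for some bounded $b,c$,
$$
f_r+\tfrac12f_{yy}+(b-\kappa/y)f_y+cf\le0
$$
for $r<T$ and $y$ in the interior of $\Omega$. Suppose also that $f(T,\cdot)\ge0$ and, in the half-line case, that $f(\cdot,0)\ge0$. Then $f\ge0$.

*Proof.* Let $f_0=e^{\Lambda(T-r)}(1+y^2)$. For large $\Lambda$, the operator above applied to $f_0$ is strictly negative. Let $\delta>0$. If the compact set $\{f+\delta f_0\le0\}$ is nonempty, take a point in it with maximal $r$. Then $r<T$ and $y$ is interior. At this point $f+\delta f_0$ and its $y$-derivative vanish, while its second $y$-derivative and its right $r$-derivative are nonnegative. So the operator applied to $f+\delta f_0$ is nonnegative there, a contradiction. Now let $\delta\to0$. ∎

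**Proposition 5 (concavity in $\log q$).** Let $q,\tilde q$ be paths and $h\in\mathbb R$, and let $\gamma$ be associated with $(q,h)$. Then
$$
\psi(\tilde q;h)+\tfrac12\int\gamma(q)\,q\,\log\frac{\tilde q}{q}\ \le\ \psi(q;h).
$$

*Proof.* First consider paths with $k$ steps of equal length and values $0<q_1<\dots<q_k$. By the Cole–Hopf formula, $\psi$ is smooth in these values. By Lemma 3,
$$
\partial_{q_l}\psi=-\frac{p_l}{2k},\qquad\text{where } p_l(q)=\gamma(q_l).
$$
Let $\mathcal L=\partial_r+\frac12\partial_y^2+\zeta M\partial_y$. Then $\mathcal LM=0$. Also $p_l=U(0,h)$, where
$$
\mathcal LU=0\ \text{ on }[0,q_l)\times\mathbb R,\qquad U(q_l,\cdot)=M(q_l,\cdot)^2 .
$$
The function $U$ is nonnegative and even in $y$. The Cole–Hopf formula shows that $M$ and $U$ are smooth with bounded derivatives in $y$, and in the scale parameter $b\approx1$ introduced below. These derivatives are continuous and piecewise smooth in $r$. Hence the functions below have the regularity that Lemma 4 requires.

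We have $\mathcal LU_y+\zeta M_yU_y=0$, with terminal value $2MM_y$. Therefore $U_y\ge0$ for $y\ge0$.

*Step 1: $\partial_{q_j}p_l\le0$ for $j\ne l$.* Decreasing $q_j$ replaces $\zeta$ by some $\hat\zeta\ge\zeta$. Denote the new objects by hats. For $y\ge0$,
$$
(\hat{\mathcal L}+\hat\zeta M_y)(\hat M-M)=-(\hat\zeta-\zeta)MM_y\le0,
$$
so $\hat M\ge M\ge0$ there. Consequently, on all of $\mathbb R$,
$$
\hat{\mathcal L}(\hat U-U)=-(\hat\zeta\hat M-\zeta M)U_y\le0 ,
$$
and the terminal value $\hat M^2-M^2$ is nonnegative. Hence $\hat U\ge U$.

*Step 2: scaling.* Replace $q$ by $b^2q$ and rescale time by $b^2$. Both $f=M$ and $f=U$ then solve
$$
f_r+b^2\big(\tfrac12f_{yy}+\zeta Mf_y\big)=0,
$$
with $\zeta$ and the terminal times unchanged. Apply $J=b\partial_b+y\partial_y$ and set $b=1$. This gives
$$
\mathcal L(Jf)=-\zeta\,(M+JM)\,f_y .
$$
For $f=M$ we obtain $(\mathcal L+\zeta M_y)JM\le0$ on $y\ge0$. The terminal value is $y/\cosh^2y$, and $JM$ is odd. So $JM\ge0$ for $y\ge0$.

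For $f=U$ we then obtain $\mathcal L(JU)\le0$ on $\mathbb R$, with terminal value $2M\,JM\ge0$. So $JU\ge0$.

*Step 3: $yU_y\le2U$.* Put $w=M-yM_y$ and $v=2U-yU_y$. If $\mathcal Lf=0$, then $\mathcal L(yf_y)=f_{yy}+\zeta wf_y$. Using $w_y=-yM_{yy}$ and $v_y=U_y-yU_{yy}$, we get for $y>0$
$$
\mathcal Lw-\frac{w_y}y+\zeta M_yw=0,\qquad \mathcal Lv-\frac{v_y}y=-\frac{U_y}y-\zeta wU_y .
$$
The function $w$ vanishes at $y=0$ and has terminal value $\tanh y-y/\cosh^2y\ge0$. So $w\ge0$ for $y\ge0$. The function $v$ equals $2U\ge0$ at $y=0$ and has terminal value $2Mw\ge0$. So $v\ge0$ for $y\ge0$, and by evenness on all of $\mathbb R$.

*Step 4: conclusion.* Adding Steps 2 and 3 gives $b\partial_bU+2U=JU+v\ge0$. At $(0,h)$ this reads
$$
p_l+\sum_jq_j\,\partial_{q_j}p_l\ge0 .
$$
In the variables $\log q_l$, which range over a convex set, the Hessian of $-2k\psi$ has entries $q_lq_j\partial_{q_j}p_l+\mathbf 1_{j=l}\,q_lp_l$. It is symmetric, with nonpositive off-diagonal entries and nonnegative row sums. It is therefore positive semi-definite. The tangent-line inequality proves the proposition for two step paths of this kind.

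For general $q$, and $\tilde q$ bounded away from $0$, approximate both boundedly and almost everywhere by such step paths, keeping the second bounded away from $0$. Then use (2.2), the continuity of $\gamma$ in $\mu$, and dominated convergence. For general $\tilde q$, apply the result to $\tilde q+\delta$, use $\log\tilde q\le\log(\tilde q+\delta)$, and let $\delta\to0$. ∎

## 3. The optimal order parameter

From now on we work in the setting of Theorem 1. Take $Q=2B$. By (1.1), $L$ maps $[0,1]^n$ into $[0,Q]^n$.

Given measures $\mu_1,\dots,\mu_n$ on $[0,Q]$, let $m_s,\gamma_s,\chi_s$ be associated with $(\mu_s,h_s)$. For $r\in[0,Q]^n$ write $\gamma(r)=(\gamma_s(r_s))_s$ and
$$
e(r)=\sum_s\alpha_s\big(r_s\gamma_s(r_s)-\chi_s(r_s)\big)-\xi(\gamma(r)).
$$

We use the classical rearrangement inequality. If bounded random variables $A_1,A_2$ have quantile functions $a_1,a_2$, and $f_1,f_2$ are nondecreasing, then $\mathbb Ef_1(A_1)f_2(A_2)\le\int f_1(a_1)f_2(a_2)$.

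**Proposition 6.** There is an order parameter $p^*$ with the following properties. Put $q^*=Lp^*$ and let $\mu_s$ be the law of $q^*_s$. Then $p^*=\gamma(q^*)$, and $q^*(u)$ minimizes $e$ for every $u$. Moreover, $\mathcal G(p^*)=\mathcal R(p^*)$. If $D$ is positive semi-definite, $p^*$ minimizes $\mathcal R$.

*Proof.* For a probability measure $\nu$ on $[0,Q]^n$, let $e_\nu$ be the function $e$ built from the marginals of $\nu$. It is jointly continuous in $(\nu,r)$. The correspondence
$$
\nu\mapsto\Big\{\nu':\int e_\nu\,d\nu'=\min e_\nu\Big\}
$$
acts on the weakly compact convex set of probability measures on $[0,Q]^n$. It has nonempty convex values and a closed graph. By the Kakutani–Fan–Glicksberg theorem it has a fixed point $\nu$.

Write $e=e_\nu$, and let $q_s^*$ be the right-continuous quantile function of the $s$-th marginal of $\nu$. Since the entries of $D$ are nonnegative, rearrangement gives
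$$
\int e(q^*)\le\int e\,d\nu=\min e .
$$
So $q^*(u)$ minimizes $e$ for almost every $u$, and by right-continuity for every $u$.

Next,
$$
\partial_{r_s}e=\alpha_s\gamma_s'(r_s)\big(r_s-(L\gamma(r))_s\big),\qquad (L\gamma(r))_s\in[0,Q].
$$
If $r_s\neq(L\gamma(r))_s$, moving $r_s$ slightly towards $(L\gamma(r))_s$ decreases $e$. Every minimizer therefore satisfies $r=L\gamma(r)$. Thus $p^*:=\gamma(q^*)$ satisfies $Lp^*=q^*$, and Proposition 5 gives $\mathcal G(p^*)=\mathcal R(p^*)$.

Since $\sum_s\alpha_sv_s(Lv)_s=2\xi(v)$, we have
$$
e_*:=\min e=\int\xi(p^*)-\sum_s\alpha_s\int\chi_s(q^*_s),\qquad e_*\le e(0)\le0. \tag{3.1}
$$

Now let $D$ be positive semi-definite. For $v\in[0,1]^n$ and $r=Lv$,
$$
\xi(v)-\sum_s\alpha_s\chi_s(r_s)=e(r)+\xi\big(v-\gamma(r)\big)\ge e_* .
$$
By Lemma 3 and (3.1), every order parameter $p$ satisfies
$$
\mathcal R(p)-\mathcal R(p^*)\ge\frac12\int\Big[\xi(p)-\sum_s\alpha_s\chi_s\big((Lp)_s\big)\Big]-\frac{e_*}2\ge0. \qquad∎
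$$

We transfer objects from species to sites by setting $p_i=p_s$, $\gamma_i=\gamma_s$, and so on, for $i\in I_s$. By (1.1), $2(Sp)_i=(Lp)_s$ and $p\cdot Sp=N\xi(p)$.

The minimality in Proposition 6 extends to vectors that are not constant on species:
$$
\sum_i\big(r_i\gamma_i(r_i)-\chi_i(r_i)\big)-\gamma(r)\cdot S\gamma(r)\ \ge\ Ne_*\qquad\text{for all }r\in[0,Q]^N. \tag{3.2}
$$
To see this, let $\tilde r_s$ be the quantile function of the empirical law of $(r_i)_{i\in I_s}$. By (1.1) and the symmetry of $S$, the restriction of $S$ to $I_s\times I_{s'}$ is $N\alpha_s\alpha_{s'}D_{ss'}$ times a probability measure with uniform marginals. By rearrangement, the left side of (3.2) is at least $N\int e(\tilde r)\ge Ne_*$.

## 4. Interpolation with one parameter per site and level

### 4.1 Definitions and derivatives

Fix an integer $K\ge2$, and put
$$
\theta=\frac1{K+1},\qquad x_*=\theta\sqrt B .
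$$
The parameters are $t\in[0,1]$, vectors $a_l\in[0,\infty)^N$ and $x_l\in\mathbb R^N$ for $1\le l\le K$, and a function $\varphi:\{\pm1\}^N\to\mathbb R$. Write $q_l=a_1+\dots+a_l$ and $\varphi_h(\sigma)=h\cdot\sigma$.

Let $z_l,z_l'$ be standard Gaussian vectors in $\mathbb R^N$, independent of each other and of $g$. Set
$$
Y_l=\sum_{k\le l}\big(\sqrt{a_k}\circ z_k'+x_k\circ z_k\big),\qquad X_{K+1}=\varphi(\sigma)+\sqrt t\,H(\sigma)+\sigma\cdot Y_K ,
$$
$$
X_K=\log\sum_\sigma e^{X_{K+1}},\qquad X_{l-1}=\frac1{l\theta}\log\mathrm E_l\,e^{l\theta X_l}\quad(1\le l\le K).
$$
Here $\mathrm E_l$ integrates the variables of level $l$. These are $(z_l,z_l')$, together with $g$ when $l=1$. Thus $X_0$ is deterministic, and $X_l$ is a function of $(g,Y_l)$ for $1\le l\le K$. Define
$$
F(t,a,x,\varphi)=X_0-\frac t2\,\mathbf 1\cdot S\mathbf 1-\frac12\sum_{i,l}\big(a_{i,l}+x_{i,l}^2\big).
$$
It depends on $(a,x)$ only through $a+x\circ x$. By the Cole–Hopf recursion, for $\lambda\in\mathbb R^N$,
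$$
F(0,a,0,\varphi_\lambda)=\sum_i\psi\Big(\theta\delta_0+\theta\sum_{l=1}^K\delta_{q_{i,l}};\ \lambda_i\Big). \tag{4.1}
$$

In Sections 4–6, $\mathbb E$ denotes expectation under the probability measure on $(g,z,z',\sigma)$ with density
$$
\prod_{l=1}^{K+1}e^{l\theta(X_l-X_{l-1})}=\exp\Big(X_{K+1}-\theta\sum_{l=0}^KX_l\Big) \tag{4.2}
$$
with respect to Gaussian measure times counting measure. Let $\mathcal F_l$ be generated by the Gaussians of levels at most $l$, with $\mathcal F_0$ trivial.

Differentiating the recursion in a parameter gives, for $1\le l\le K+1$,
$$
\dot X_{l-1}=\mathbb E[\dot X_l\mid\mathcal F_{l-1}],\qquad \ddot X_{l-1}=\mathbb E[\ddot X_l\mid\mathcal F_{l-1}]+l\theta\operatorname{Var}(\dot X_l\mid\mathcal F_{l-1}).
$$
If $X_{K+1}$ is affine in the parameter, it follows that
$$
\dot X_l=\mathbb E[\dot X_{K+1}\mid\mathcal F_l],\qquad \ddot X_l\ge(l+1)\theta\operatorname{Var}(\dot X_{K+1}\mid\mathcal F_l). \tag{4.3}
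$$
In particular, $X_l$ is convex in $(g,Y_l)$. Also $F$ is convex in $\varphi$, and its gradient in $\varphi$ is the law of $\sigma$.

Put
$$
M_l=\mathbb E[\sigma\mid\mathcal F_l],\qquad \Gamma_l=\operatorname{Cov}(\sigma\mid\mathcal F_l),\qquad T_l=\sigma\circ M_l,\qquad Z_l=\sigma\circ z_l,
$$
and let $Z=(Z_l)_{l\le K}\in\mathbb R^{NK}$. By (4.3),
$$
\nabla_{Y_l}X_l=M_l,\qquad \nabla^2_{Y_l}X_l\succeq(l+1)\theta\,\Gamma_l,\qquad \nabla_x^2X_0\succeq\theta\operatorname{Cov}(Z). \tag{4.4}
$$
Let $\pi_l=\mathbb ET_l=\mathbb E[M_l\circ M_l]$. Since $(M_l)$ is a martingale, $0\le\pi_1\le\dots\le\pi_K\le\mathbf 1$. A bar denotes centering, $\bar V=V-\mathbb EV$, and we write $\|V\|=(\mathbb E|V|^2)^{1/2}$.

Suppose a Gaussian coordinate $G$ of level $k$ enters $X_{K+1}$ through the term $\sqrt v\,f(\sigma)G$. Integration by parts against (4.2) gives
$$
\partial_vX_0=\frac{\mathbb E[f(\sigma)G]}{2\sqrt v}=\frac12\Big(\mathbb Ef^2-\theta\sum_{l=k}^K\mathbb E\big(\mathbb E[f\mid\mathcal F_l]\big)^2\Big).
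$$
Therefore
$$
\nabla_{a_k}F=-\frac\theta2\sum_{l\ge k}\pi_l,\qquad \partial_tF=-\frac\theta2\sum_{l=1}^K\sum_{i,j}S_{ij}\,\mathbb E\big(\mathbb E[\sigma_i\sigma_j\mid\mathcal F_l]\big)^2 . \tag{4.5}
$$
The right sides are continuous, so $F$ is $C^1$ up to the boundary in $(t,a)$. Since
$$
\mathbb E\big(\mathbb E[\sigma_i\sigma_j\mid\mathcal F_l]\big)^2=\mathbb E\big[\sigma_i\sigma_j(M_{i,l}M_{j,l}+\Gamma_{l,ij})\big],
$$
we can write
$$
\partial_tF=-\frac\theta2\sum_l\pi_l\cdot S\pi_l-\frac{\mathcal E}2,\qquad
\mathcal E=\theta\sum_{l=1}^K\Big(\mathbb E\,\bar T_l\cdot S\bar T_l+\sum_{i,j}S_{ij}\,\mathbb E[\sigma_i\sigma_j\Gamma_{l,ij}]\Big). \tag{4.6}
$$

At $(t,a,x,\varphi)=(1,0,0,\varphi_h)$, the variable $X_K$ is the original log partition function. It is $\sqrt{NB}$-Lipschitz in $g$. Jensen's inequality and Gaussian concentration give $0\le X_0-NP_N\le\theta NB/2$. Together with (4.5), this yields
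$$
\Big|\frac1NF(1,0,x,\varphi_h)+\frac12\xi(\mathbf 1)-P_N\Big|\le2\theta B\qquad\text{if all }|x_{i,l}|\le2x_* . \tag{4.7}
$$

We also record a summation by parts. Given $\pi_1',\dots,\pi'_K\in\mathbb R^N$, set $\pi_0=\pi_0'=0$ and
$$
\Delta_k=\sum_{l\ge k}(\pi_l-\pi_l'),\qquad b_k=S\big(\pi_k+\pi_k'-\pi_{k-1}-\pi_{k-1}'\big).
$$
Then
$$
\sum_l\big(\pi_l\cdot S\pi_l-\pi_l'\cdot S\pi_l'\big)=\sum_k\Delta_k\cdot b_k . \tag{4.8}
$$
If a function $W$ satisfies $\nabla_{q_l}W=-\frac\theta2\pi_l'$ for all $l$, then $\nabla_{a_k}(F-W)=-\frac\theta2\Delta_k$.

### 4.2 The error estimate

Suppose that all $x_{i,l}\ge x_*$. For $l<K$ let
$$
V_l=\frac{Z_l}{x_l}-\frac{Z_{l+1}}{x_{l+1}},
$$
and let $\mathcal A$ be the linear map $Z\mapsto(SV_l)_{l<K}$. Since $\|S\|_{\rm op}\le B$ and $\|S\|_{\rm F}^2=NB^2\varepsilon$, its operator and Frobenius norms satisfy
$$
\|\mathcal A\|_{\rm op}^2\le4B\theta^{-2},\qquad \|\mathcal A\|_{\rm F}^2\le2NB\varepsilon\,\theta^{-3}. \tag{4.9}
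$$

**Lemma 7.** If all $x_{i,l}\ge x_*$, then for all $t,a,\varphi$,
$$
|\mathcal E|\le CNB\,\theta\sqrt{\log K}+2\sqrt{NK}\,\|\mathcal A\bar Z\| .
$$

*Proof. Step 1: an exact identity.* Fix $l<K$ and a site $j$. The vector field
$$
x_{j,l}^{-1}\partial_{z_{j,l}}-x_{j,l+1}^{-1}\partial_{z_{j,l+1}}
$$
moves $Y_{j,l}$ at unit speed and fixes every other coordinate of $(Y_1,\dots,Y_K)$. In the exponent of (4.2) it therefore acts only on $-\theta X_l$. For smooth $f=f(\sigma,g,Y_1,\dots,Y_K)$, bounded with bounded derivatives, integration by parts gives
$$
\mathbb E\big[f\,(V_{j,l}+\theta T_{j,l})\big]=\mathbb E\big[\sigma_j\,\partial_{Y_{j,l}}f\big].
$$
Take $f=1$, and then $f=T_{i,k}$, which depends only on $(\sigma,g,Y_k)$. We obtain
$$
\mathbb E\big[\bar T_{i,k}(\bar V_{j,l}+\theta\bar T_{j,l})\big]=\mathbf 1_{k=l}\,\mathbb E\big[\sigma_i\sigma_j(\nabla^2_{Y_l}X_l)_{ij}\big]. \tag{4.10}
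$$

For $l<K$ put
$$
\omega_l=\theta^{-1}\|S\bar V_l\|,\qquad \delta_l=\|M_{l+1}-M_l\| .
$$
Then $\|\bar T_{l+1}-\bar T_l\|\le\delta_l$, $\ \sum_l\delta_l^2\le N$, and $\|\bar T_l\|\le\sqrt N$.

*Step 2: the first term of $\mathcal E$.* Let $\kappa_l=\mathbb E\,\bar T_l\cdot S\bar T_l$. By (4.10) with $k=l+1$,
$$
|\mathbb E\,\bar T_{l+1}\cdot S\bar T_l|\le\sqrt N\,\omega_l .
$$
Expanding $\mathbb E(\bar T_{l+1}-\bar T_l)\cdot S(\bar T_{l+1}-\bar T_l)$ gives $|\kappa_l+\kappa_{l+1}|\le B\delta_l^2+2\sqrt N\omega_l$. Sum over $l<K$ and use $|\kappa_1|,|\kappa_K|\le NB$:
$$
\Big|\sum_{l=1}^K\kappa_l\Big|\le\tfrac32NB+\sqrt N\sum_{l<K}\omega_l . \tag{4.11}
$$

*Step 3: the second term of $\mathcal E$.* Let $l<K$. By (4.10) again, $|\mathbb E\,S\bar T_{l+1}\cdot S\bar T_l|\le\|S\bar T_{l+1}\|\,\omega_l$. Expanding $\|S(\bar T_{l+1}-\bar T_l)\|^2$ gives
$$
\|S\bar T_l\|^2+\|S\bar T_{l+1}\|^2\le B^2\delta_l^2+2\|S\bar T_{l+1}\|\,\omega_l .
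$$
Hence $\|S\bar T_l\|^2\le B^2\delta_l^2+\omega_l^2$.

Let $v_i=(S_{ij}\sigma_j)_{j\le N}$. By (4.4), and by (4.10) with $k=l$,
$$
\sum_i\mathbb E[v_i\cdot\Gamma_lv_i]\le\frac{\mathbb E\big[S\bar T_l\cdot S(\bar V_l+\theta\bar T_l)\big]}{(l+1)\theta}\le\frac{2(B^2\delta_l^2+\omega_l^2)}{l+1}.
$$
The matrix $\Gamma_l$ is positive semi-definite with diagonal entries at most $1$. So $|(\Gamma_lv_i)_i|^2\le v_i\cdot\Gamma_lv_i$, and
$$
\Big|\sum_{i,j}S_{ij}\mathbb E[\sigma_i\sigma_j\Gamma_{l,ij}]\Big|=\Big|\sum_i\mathbb E\big[\sigma_i(\Gamma_lv_i)_i\big]\Big|\le\sqrt N\Big(\frac{\sqrt2\,B\delta_l}{\sqrt{l+1}}+\omega_l\Big).
$$
For $l=K$ the left side is at most $NB$. By Cauchy–Schwarz, the sum of the left sides over $l\le K$ is at most
$$
NB\big(1+\sqrt{2\log K}\big)+\sqrt N\sum_{l<K}\omega_l .
$$
Add (4.11), multiply by $\theta$, and use $\theta\sum_l\omega_l\le\sqrt K\,\|\mathcal A\bar Z\|$. ∎

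For the next two sections we fix a sufficiently large universal constant $C_0$ and put
$$
\eta=C_0B\big(\theta\sqrt{\log K}+\varepsilon^{1/2}\theta^{-5/2}+\varepsilon^{1/4}\theta^{-7/4}\big). \tag{4.12}
$$

## 5. The upper bound

**Proposition 8.** For every order parameter $p$, we have $P_N\le\mathcal G(p)+2\eta$.

*Proof.* We may assume $\mathcal G(p)<\infty$. Fix $\varphi=\varphi_h$ and omit it from the notation. Regard $p$ as indexed by sites, and put
$$
y=2Sp,\qquad c=p\circ Sp .
$$
Each $c_i$ is a path with values in $[0,B]$. Let
$$
\Lambda_i=\sup_q\Big\{\psi(q;h_i)+\int c_i\log\frac q{y_i}\Big\},
$$
so that $N\mathcal G(p)=\frac N2\xi(\mathbf 1)+\frac12\int p\cdot Sp+\sum_i\Lambda_i$.

*Step 1: a comparison function.* Let $J_l=[\frac{l-1}K,\frac lK)$. Let $\hat c_l\in\mathbb R^N$ be the average of $c$ over $J_l$, and let $\hat q$ equal $q_l$ on $J_l$. For $t<1$ define
$$
W(t,a)=\theta\sum_i\log2\cosh h_i+(1-\theta)\Big\{\sum_i\Lambda_i+\frac t2\int p\cdot Sp-(1-t)\int c\cdot\log\frac{\hat q}{(1-t)y}\Big\}.
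$$
This equals $+\infty$ if $q_{i,l}=0<\hat c_{i,l}$ for some $(i,l)$, and is finite otherwise.

The measure in (4.1) is $\theta\delta_0+(1-\theta)\operatorname{Law}(\hat q_i)$. By (4.5), the convexity of $\psi$ in the measure, and the definition of $\Lambda_i$,
$$
F(0,a,x)\le F(0,a,0)\le W(0,a). \tag{5.1}
$$

Where $W$ is finite, we have $\nabla_{q_l}W=-\frac\theta2\pi_l'$, with
$$
\pi_l'=2(1-t)\,\frac{\hat c_l}{q_l}\qquad(\pi'_{i,l}=0\text{ if }\hat c_{i,l}=0).
$$
We also have
$$
\partial_tW=(1-\theta)\Big\{-\frac12\int p\cdot Sp+\int c\cdot\log\frac{\hat q}{(1-t)y}\Big\}.
$$

For $v\ge0$, apply $w\ge1+\log w$ to $w=v_iv_j/(p_ip_j)$ for each pair with $S_{ij}p_ip_j>0$. This gives
$$
v\cdot Sv\ge p\cdot Sp+2c\cdot\log(v/p).
$$
Use this at $u\in J_l$ with $v=\pi_l'$. In the coordinates where $c>0$,
$$
\frac vp=\frac{(1-t)y}{q_l}\circ\frac{\hat c_l}{c} .
$$
Integrating over $u$ gives
$$
\frac\theta2\sum_l\pi_l'\cdot S\pi_l'\ \ge\ -\partial_tW-(1-\theta)\sum_l\int_{J_l}c\cdot\log\frac c{\hat c_l}\ \ge\ -\partial_tW-\theta NB. \tag{5.2}
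$$
For the last step, $\log w\le w-1$ shows that $\int_{J_l}c_i\log(c_i/\hat c_{i,l})$ is at most $K^{-1}$ times the oscillation of $c_i$ on $J_l$. These oscillations sum over $l$ to at most $B$.

*Step 2: a contact point.* Fix $t_1\in(0,1)$. On $[0,t_1]\times[0,\infty)^{NK}\times\mathbb R^{NK}$ consider
$$
\Psi(t,a,x)=F(t,a,x)-W(t,a)-\frac12\sum_{i,l}(x_{i,l}-2x_*)^2-\eta Nt .
$$
By (4.5), $F(t,a,x)\le F(0,a,0)$. Raising all the exponents $l\theta$ in the recursion to $K\theta=1-\theta$ can only increase $X_0$. This shows that
$$
F(0,a,0)\le\text{const}-\frac\theta2\sum_iq_{i,K}.
$$
The function $-W$ is upper semicontinuous and grows at most logarithmically in $a$. Hence $\Psi$ attains its maximum, at a point where $W$ is finite. Suppose that $t>0$ at this point.

By (4.5), $\partial_{x_{i,l}}F=-w_{i,l}x_{i,l}$ for some $w_{i,l}\in[0,1]$. Stationarity in $x$ gives $x_{i,l}=2x_*/(1+w_{i,l})\ge x_*$. The second-order condition in $x$ gives $\nabla_x^2X_0\preceq2I$. By (4.4), $\operatorname{Cov}(Z)\preceq2\theta^{-1}I$. Thus $\|\mathcal A\bar Z\|^2\le4NB\varepsilon\theta^{-4}$ by (4.9), and Lemma 7 gives
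$$
|\mathcal E|\le\eta N. \tag{5.3}
$$

The first-order conditions in $a$ say that $\Delta_{i,k}\ge0$, with equality if $a_{i,k}>0$. We claim that $\pi'_{i,k-1}\le\pi'_{i,k}$ for $2\le k\le K$.

* If $a_{i,k}=0$, this holds because $q_{i,k}=q_{i,k-1}$ and $\hat c_{i,k}\ge\hat c_{i,k-1}$.
* If $a_{i,k}>0$, then $\Delta_{i,k}=0$. With $\Delta_{K+1}=0$, we get
$$
\pi'_{i,k-1}=\pi_{i,k-1}-\Delta_{i,k-1}\le\pi_{i,k}+\Delta_{i,k+1}=\pi'_{i,k}.
$$

Hence all $b_k\ge0$, and (4.8) gives $\sum_l\pi_l\cdot S\pi_l\ge\sum_l\pi_l'\cdot S\pi_l'$. Combining this with (4.6), (5.2) and (5.3),
$$
\partial_t\Psi\le\theta NB+\tfrac12\eta N-\eta N<0 .
$$
This is impossible at a maximum with $t>0$. So the maximum is at $t=0$, and (5.1) shows that $\Psi\le0$ everywhere.

*Step 3: conclusion.* Evaluate $\Psi$ at $t=t_1$, $a_{i,l}=1-t_1$ and $x_{i,l}=2x_*$, and let $t_1\to1$. The logarithmic term of $W$ tends to $0$. Also $\Lambda_i\ge\psi(y_i;h_i)\ge\log2\cosh h_i-B$, by (2.2). Therefore
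$$
F(1,0,2x_*\mathbf 1)\le\sum_i\Lambda_i+\frac12\int p\cdot Sp+\theta NB+\eta N .
$$
The claim follows from (4.7). ∎

## 6. The lower bound

We begin with a concentration inequality. Write $d_H$ for Hamming distance.

**Lemma 9.** Let $\sigma$ have a product law on $\{\pm1\}^N$. Let $f$ take values in a Euclidean space and satisfy $|f(\sigma)-f(\sigma')|^2\le\kappa\,d_H(\sigma,\sigma')$. Then, for every linear map $A$,
$$
\|A\bar f\|^2\le C\kappa\sqrt N\,\|A\|_{\rm op}\|A\|_{\rm F}.
$$

*Proof.* If a set $\Omega$ has probability at least $1/2$, the bounded differences inequality gives $\mathbb P(d_H(\sigma,\Omega)\ge r)\le2e^{-r^2/N}$. Let $v$ be a unit vector. Apply this to the sets where $v\cdot f$ is at most, and at least, its median. We get
$$
\mathbb P\big(|v\cdot f-\text{median}|\ge r\big)\le4e^{-r^4/(\kappa^2N)},
\qquad\text{hence}\qquad
\mathbb E\exp\frac{|v\cdot\bar f|^4}{C\kappa^2N}\le2 .
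$$

Let $\Pi$ be an orthogonal projection of rank at most $j$. The unit sphere of its range has a $\frac12$-net with at most $5^j$ points, and $|\Pi\bar f|\le2\max_v|v\cdot\bar f|$ over this net. By Jensen's inequality, $\mathbb E|\Pi\bar f|^4\le C\kappa^2N\log(2\cdot5^j)$. Thus
$$
\|\Pi\bar f\|^2\le C\kappa\sqrt{Nj}.
$$

Let $s_1\ge s_2\ge\cdots$ be the singular values of $A\ne0$. Group its right singular vectors into consecutive blocks of size $j$. Then
$$
\|A\bar f\|^2\le C\kappa\sqrt{Nj}\sum_{k\ge0}s_{kj+1}^2\le C\kappa\sqrt{Nj}\,\Big(\|A\|_{\rm op}^2+\frac{\|A\|_{\rm F}^2}j\Big).
$$
Take $j=\lceil\|A\|_{\rm F}^2/\|A\|_{\rm op}^2\rceil$. ∎

**Lemma 10.** Suppose that all $x_{i,l}=x_*$, that all $q_{i,K}\le2B$, and that the law of $\sigma$ under (4.2) is a product measure. Then $|\mathcal E|\le\eta N$.

*Proof.* Let $G=(g,z,z')$, and write $X_{K+1}=\varphi(\sigma)+\mathsf v(\sigma)\cdot G$. By (4.2), the conditional law of $G$ given $\sigma$ is $\nu_{\mathsf v(\sigma)}$, where
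$$
\nu_v(dG)\propto\exp\Big(v\cdot G-\tfrac12|G|^2-\theta\sum_{l=1}^KX_l\Big)dG .
$$
The functions $X_1,\dots,X_K$ are convex in $G$ and do not depend on $\sigma$.

By the Brascamp–Lieb inequality [BL], a probability density $e^{-U}$ with $\nabla^2U\succeq I$ has covariance at most $I$. This applies to $\nu_v$ for every $v$, and it has two consequences. First, $\operatorname{Cov}(Z\mid\sigma)\preceq I$. Second, the mean of $\nu_v$ is $1$-Lipschitz in $v$, because its Jacobian is the covariance.

The bound on the row sums gives
$$
|\mathsf v(\sigma)-\mathsf v(\sigma')|^2\le\big(8B+4(2B+Kx_*^2)\big)\,d_H(\sigma,\sigma')\le20B\,d_H(\sigma,\sigma').
$$
Integration by parts gives
$$
\mathbb E[z_{i,l}\mid\sigma]=x_*\Big(\sigma_i-\theta\sum_{k\ge l}\mathbb E[M_{i,k}\mid\sigma]\Big)\in[-2x_*,2x_*].
$$
Let $f(\sigma)=\mathbb E[Z\mid\sigma]=(\sigma_i\,\mathbb E[z_{i,l}\mid\sigma])_{i,l}$. The last two displays and $Kx_*^2\le B$ give
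$$
|f(\sigma)-f(\sigma')|^2\le CB\,d_H(\sigma,\sigma').
$$

By the conditional variance formula, Lemma 9 and (4.9),
$$
\|\mathcal A\bar Z\|^2\le\|\mathcal A\|_{\rm F}^2+\|\mathcal A\bar f\|^2\le2NB\varepsilon\theta^{-3}+CNB^2\varepsilon^{1/2}\theta^{-5/2}.
$$
Now apply Lemma 7. ∎

**Proposition 11.** With $p^*$ as in Proposition 6, we have $P_N\ge\mathcal R(p^*)-2\eta$.

*Proof.* Fix all $x_{i,l}=x_*$ and omit $x$ from the notation. Let $m_i,\gamma_i,\chi_i$ be associated with $(q_i^*,h_i)$. Let $\rho$ be the product measure on $\{\pm1\}^N$ with means $m_i$. It has full support. Write $\rho(\varphi)=\int\varphi\,d\rho$.

*Step 1: a comparison function.* Fix $t_1\in(0,1)$ and consider the compact set
$$
\mathcal D=\{(t,a):\ 0\le t\le t_1,\ a\ge0,\ q_{i,K}\le2B(1-t)\text{ for all }i\}.
$$
On $\mathcal D$ put $r_l=q_l/(1-t)\in[0,Q]^N$ and
$$
W(t,a)=\sum_i\Big(\psi(q_i^*;h_i)-h_im_i+\frac12\int\chi_i(q_i^*)\Big)+\frac t2Ne_*-\frac{(1-t)\theta}2\sum_{i,l}\chi_i(r_{i,l}).
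$$
Then $\nabla_{q_l}W=-\frac\theta2\pi_l'$, where $\pi_l'=\gamma(r_l)\in[0,1]^N$ is nondecreasing in $l$. By (3.2) and $e_*\le0$,
$$
\partial_tW=\frac{Ne_*}2-\frac\theta2\sum_{i,l}\big(r_{i,l}\gamma_i(r_{i,l})-\chi_i(r_{i,l})\big)\le-\frac\theta2\sum_l\pi_l'\cdot S\pi_l' . \tag{6.1}
$$

Define
$$
\Psi(t,a,\varphi)=F(t,a,\varphi)-\rho(\varphi)-W(t,a)+\eta Nt .
$$

*Step 2: $\Psi\ge-\theta NB$ at $t=0$.* Let $\tilde\mu_i=\theta\delta_0+\theta\sum_l\delta_{q_{i,l}+lx_*^2}$. Since $|m_i|<1$, the function $\lambda\mapsto\psi(\tilde\mu_i;\lambda)-\lambda m_i$ has a minimizer $\lambda_i$.

For $t=0$ and $\varphi=\varphi_\lambda$, the measure (4.2) factorizes over sites, and $\mathbb E\sigma_i=\partial_\lambda\psi(\tilde\mu_i;\lambda_i)=m_i$. So $\sigma$ has law $\rho$. Thus $\varphi_\lambda$ is a critical point, and hence a minimizer, of the convex function $\varphi\mapsto F(0,a,\varphi)-\rho(\varphi)$. For every $\varphi$ we get
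$$
F(0,a,\varphi)-\rho(\varphi)\ge\sum_i\big(\psi(\tilde\mu_i;\lambda_i)-\lambda_im_i\big)\ge W(0,a)-\theta NB .
$$
In the last step we removed the shifts $lx_*^2\le\theta B$ using (2.2), and then applied Lemma 3.

*Step 3: the minimum is at $t=0$.* Adding a constant to $\varphi$ does not change $\Psi$. By Jensen's inequality, $X_0\ge\max\varphi$. Since $\rho$ has full support, the sets $\{\varphi:\rho(\varphi)=0,\ \max\varphi\le R\}$ are compact. So $\Psi$ attains its minimum over $(t,a)\in\mathcal D$ and all $\varphi$.

At a minimizer, stationarity in $\varphi$ says that the law of $\sigma$ is exactly $\rho$. Lemma 10 therefore gives $|\mathcal E|\le\eta N$ there.

Suppose that $t>0$ at the minimizer. The vectors $b_k$ in (4.8) are nonnegative, and
$$
\sum_kb_k=S(\pi_K+\pi_K')\le2B\,\mathbf 1 .
$$
Hence $(t-\delta,a+\delta b)\in\mathcal D$ for small $\delta>0$. By (4.6), (4.8) and (6.1), the derivative of $\Psi$ in this direction is
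$$
\frac\theta2\sum_l\pi_l\cdot S\pi_l+\frac{\mathcal E}2+\partial_tW-\eta N-\frac\theta2\sum_k\Delta_k\cdot b_k\ \le\ \frac{\mathcal E}2-\eta N<0 .
$$
This contradicts minimality. Hence $\Psi\ge-\theta NB$ everywhere.

*Step 4: conclusion.* Evaluate $\Psi$ at $(t_1,0,\varphi_h)$ and let $t_1\to1$. Using $\rho(\varphi_h)=h\cdot m$ and (3.1), we obtain
$$
F(1,0,\varphi_h)\ge\sum_i\psi(q_i^*;h_i)+\frac N2\int\xi(p^*)-\theta NB-\eta N .
$$
The claim follows from (4.7). ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Propositions 6, 8 and 11 give
$$
\inf\mathcal G-2\eta\ \le\ \mathcal G(p^*)-2\eta\ \le\ P_N\ \le\ \inf\mathcal G+2\eta. \tag{7.1}
$$
If $\varepsilon=0$, let $K\to\infty$. Otherwise $0<\varepsilon\le1$, and we take $K=\lceil2\varepsilon^{-1/11}\rceil$. By (4.12),
$$
\eta\le CB\,\varepsilon^{1/11}\sqrt{\log(3/\varepsilon)}\le CB\,\varepsilon^{1/12}.
$$
This proves (1.2).

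The order parameter $p^*$ was chosen using only the datum and $B$. Apply (7.1) to the block realizations (a) of the same datum with $kN$ sites. They have the same row sums, and their $\varepsilon$ tends to $0$ as $k\to\infty$. Hence $\mathcal G(p^*)=\inf\mathcal G$. The remaining assertions follow from Proposition 6. ∎

*Proof of Corollary 2.* First let the couplings be Gaussian. Take $S_{ij}=\beta^2/(2d)$ for adjacent $i,j$, and $S_{ij}=0$ otherwise. This realizes the datum $n=1$, $D=\beta^2/2$, which is positive semi-definite. With $B=\max(1,\beta^2/2)$ we have $\varepsilon\le1/d$. Theorem 1 gives the first error term.

For general couplings, replace the $Nd/2$ couplings by Gaussians one at a time, as in [CH, Ch]. The third derivative of the log partition function in one coupling is at most $C\beta^3d^{-3/2}$ in absolute value. By Taylor's formula, each replacement changes its expectation by at most $C\beta^3d^{-3/2}\,\mathbb E|J|^3$. This gives the second error term.

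For the ground state take $h=0$. The pressure divided by $\beta$ differs from the normalized expected maximum by at most $(\log2)/\beta$. The same bound for the SK model gives $|P_{\rm SK}(\beta,0)/\beta-P_*|\le(\log2)/\beta$. Choose $\beta=d^{1/24}$. ∎
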